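\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\swapnumbers
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{claim}{Claim}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\C{\mathbb C}\def\P{\mathbb P}
\def\A{\mathbb A}\def\Gm{\mathbb G_m}\def\g{\mathfrak g}
\def\X{\mathfrak X}\def\MM{\mathfrak M}\def\CC{\mathfrak C}
\def\M{\mathcal M}\def\V{\mathcal V}\def\O{\mathcal O}\def\L{\mathcal L}
\def\F{\mathcal F}\def\G{\mathcal G}\def\K{\mathcal K}\def\SS{\mathcal S}
\def\Si{\Sigma}\def\Ga{\Gamma}\def\be{\beta}\def\ze{\zeta}\def\de{\delta}
\def\ev{\operatorname{ev}}\def\vir{\mathrm{vir}}\def\ch{\mathrm{ch}}
\def\Tr{\operatorname{Tr}}\def\lan{\langle}\def\ran{\rangle}\def\x{\times}

\title{The Quantum Kirwan Map and the Integrality of Mirror Maps}
\author{Claude}
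\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a quotient of a smooth affine variety by a reductive group, or the zero locus of a section of a vector bundle on such a quotient. In the semipositive case, vortices on the plane with Chern number zero force a rescaling of the Novikov variables in the quantum Kirwan map. This rescaling is the mirror map. We prove that it has integer coefficients. In fact, it is an infinite product whose exponents are Euler characteristics on moduli stacks of quasimaps. We also prove integrality for the mirror maps of complete intersections in an arbitrary Fano manifold, and for all Batyrev--Borisov mirror maps. As an application, the regularized quantum period of every Fano manifold is integral and satisfies the Gauss congruences.
\end{abstract}

\maketitle
\tableofcontents

\section{Main result and motivation}\label{sec:main}

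Let $G$ be a connected complex reductive group with Lie algebra $\g$, acting on a smooth affine variety $M$. We choose a character $\theta$ of $G$, an equivariant vector bundle $F\to M$, and an invariant section $s$ of $F$ with zero scheme $W$. Our standing hypothesis is the following.

\medskip
\noindent{\bf (H)} \emph{Every $\theta$-semistable point of $M$ is stable. On the semistable part $W^{ss}$ of $W$ the group acts freely and $s$ is transverse to the zero section.}
\medskip

The quotient $Y:=W^{ss}/G$ is then smooth, and projective over $Y_0:=\operatorname{Spec}\C[W]^G$. We take it to be non-empty and connected. It is an open substack of $\X:=[W/G]$. For $F=0$ it is the symplectic quotient of the aspherical manifold $M$ by a maximal compact subgroup of $G$.

A \emph{quasimap} is a morphism $u$ from a complete nodal curve to $\X$ that sends all but finitely many points to $Y$, including all nodes and markings. The exceptional points are its \emph{base points}. The degrees of the pullbacks of line bundles define the class $\be\in\operatorname{Hom}(\operatorname{Pic}^GM,\Z)$ of $u$, and
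\[c(\be):=\be\big(\det TM\otimes\det F^{-1}\big)\]
is its \emph{Chern number}. We call the data \emph{semipositive} iff every quasimap from $\P^1$ has $c(\be)\geq0$. This is automatic in the Calabi--Yau case, in which $\det TM\cong\det F$ equivariantly. Formal series in the symbols $Q^\be$ are completed with respect to the $\theta$-degree, as in \cite{CK}.

Quasimaps from $\P^1$ with $u(\infty)\in Y$ are the algebraic counterpart of symplectic vortices on the plane \cite{VW}. Let $\Gm$ act on $\P^1$ with tangent weight $z$ at $0$, and let $\F_\be$ be the fixed locus in the space of these quasimaps of class $\be$. The \emph{$I$-function} is
\begin{equation}\label{eq:I}
I:=1+\sum_{\be\neq0}Q^\be I_\be,\qquad I_\be:=(\ev_\infty)_*\frac{[\F_\be]^\vir}{e(N^\vir)}\in H^*(Y;\Q)[z,z^{-1}].
\end{equation}
When $M$ is a vector space, it is the hypergeometric series of \cite{Gi} or its non-abelian version \cite{We}. The term $I_\be$ is homogeneous of complex degree $-c(\be)$. In the semipositive case we therefore have $I=I_0+I_1z^{-1}+O(z^{-2})$ with $I_0\in\Q[[Q]]$, and
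\[\tau:=I_1/I_0=\tau^0+\tau^2,\qquad\tau^j\in H^j(Y;\Q)[[Q]].\]
The \emph{mirror map} multiplies the Novikov variable of a complete curve $C\subseteq Y$ by $\exp\lan\tau^2,[C]\ran$. The mirror theorems \cite{Gi,CK,Zh} identify $I/I_0$ with the $J$-function of $Y$ at the point $\tau$.

\begin{conj}[Integrality of mirror maps]\label{conj}
In the semipositive case the series $\exp\lan\tau^2,[C]\ran$ has integer coefficients, for every complete curve $C\subseteq Y$.
\end{conj}

This question arises from the quantum Kirwan map. D.~A.~Salamon conjectured that counting vortices on the plane deforms the Kirwan map to a homomorphism into the quantum cohomology of the quotient. In F.~Ziltener's formulation \cite{Zi} the Novikov ring has \emph{integer} coefficients. C.~Woodward \cite{Wo} constructed the algebraic version of the map over $\Q$. It has a constant term, which counts unmarked vortices and plays the role of $\tau$. In order to reach the small quantum cohomology one has to absorb this term into the Novikov variables. Conjecture \ref{conj} says that the necessary substitution is defined over $\Z$, although $\tau$ itself has denominators.

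The question is also an old one in mirror symmetry, going back to B.~Lian and S.-T.~Yau \cite{LY}. For series whose coefficients are ratios of factorials, Dwork's $p$-adic method was developed by Lian and Yau, W.~Zudilin \cite{Zu}, C.~Krattenthaler and T.~Rivoal \cite{KR}, and \'E.~Delaygue \cite{De}. Given a suitable mirror family, crystalline methods yield integrality away from a set of excluded primes \cite{Vo,BV}. For semi-Fano toric manifolds the inverse mirror map counts holomorphic discs \cite{CLLT}, and for Greene--Plesser mirrors integrality was obtained from homological mirror symmetry \cite{GHHPS}. We know of no earlier general result for non-abelian $G$, not even for the complete intersections in Grassmannians of \cite{BCKS}. Our main result is the following.

\begin{thm}\label{thm:main}
Assume (H) and semipositivity. Then $\tau^0\in\Z[[Q]]$, and there are line bundles $N_\be$ on $Y$ such that for every complete curve $C\subseteq Y$ we have
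\begin{equation}\label{eq:product}
\exp\lan\tau^2,[C]\ran=\prod_{\be\neq0,\ c(\be)=0}\big(1-Q^\be\big)^{-\deg(N_\be|_C)}.
\end{equation}
In particular, Conjecture \ref{conj} holds.
\end{thm}

No prime is excluded, and neither a mirror family nor a formula for $I$ is used. The theorem applies to Calabi--Yau zero loci of homogeneous bundles in flag manifolds and quiver moduli spaces, and to non-compact Calabi--Yau quotients. For the quintic threefold, with $C$ a line, we have
\[\lan\tau^2,[C]\ran=770\,Q+717825\,Q^2+\tfrac{3225308000}3\,Q^3+\cdots,\]
and the first three degrees in (\ref{eq:product}) are $770$, $717440$ and $1075102410$.

Our method also works when no presentation as a quotient is given. Let $Y$ now be any Fano manifold, and let $L_1,\ldots,L_r$ be line bundles on $Y$, each of which is nef or has a nef dual. For a numerical curve class $\be\neq0$ we write $d_a:=L_a\cdot\be$ and $c(\be):=c_1(Y)\cdot\be-\sum_a|d_a|$, and we define
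\begin{equation}\label{eq:I Fano}
I_\be:=\ev_*\frac{[\overline M_{0,1}(Y,\be)]^\vir}{z(z-\psi)}\ \prod_{d_a>0}\ \prod_{j=1}^{d_a}(L_a+jz)\ \prod_{d_a<0}\ \prod_{j=0}^{-d_a-1}(L_a-jz).
\end{equation}
If $c\geq0$ on all curves, we obtain $I$ and $\tau$ as before. By the quantum Lefschetz theorem \cite{CG}, this $\tau$ gives the mirror map of the complete intersection cut out by the positive $L_a$, inside the total space of the negative ones.

\begin{thm}\label{thm:Fano}
Let $Y$ and $L_1,\ldots,L_r$ be as above, with $c\geq0$ on all curves. Then the conclusions of Theorem \ref{thm:main} hold for the series defined by (\ref{eq:I Fano}).
\end{thm}

The \emph{regularized quantum period} of a Fano manifold $Y$ is $1+\sum_{d\geq2}p_dt^d$, where
\[p_d:=d!\sum_{c_1(Y)\cdot\be=d}\lan\psi^{d-2}\,\mathrm{pt}\ran_{0,1,\be}.\]
We set $p_1:=0$ and write $\mu$ for the M\"obius function.

\begin{cor}\label{cor:period}
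For every Fano manifold and every $d\geq1$ the number $p_d$ is an integer, and
\[\sum_{k\mid d}\mu(k)\,p_{d/k}\equiv0\pmod d.\]
\end{cor}

The constant terms of the powers of an integral Laurent polynomial satisfy these congruences. Hence the corollary confirms, for all Fano manifolds, an arithmetic prediction of the mirror conjecture of \cite{CCGGK}.

Toric mirror symmetry also produces mirror maps for which (H) fails. These can be treated by an elementary version of our argument. Let $J=J_1\sqcup\cdots\sqcup J_r$ be a finite set, and let $v_j\in\Z^n$, for $j\in J$, be such that $0$ is the unique interior lattice point of the Minkowski sum
\[\Delta:=\sum_a\operatorname{conv}\big(\{0\}\cup\{v_j\mid j\in J_a\}\big).\]
This holds for every nef partition of a reflexive polytope. We fix $p\in J$. For $k\in\Z^J$ we write $|k|_a:=\sum_{j\in J_a}k_j$, and we define the monoid
\[\Lambda_p:=\Big\{k\in\Z^J\ \Big|\ \sum_jk_jv_j=0,\quad k_j\geq0\ \ \forall j\neq p,\quad|k|_a\geq0\ \ \forall a\Big\}.\]
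For $m\in\Z$ let $[m]_\de:=\Ga(1+m+\de)/\Ga(1+\de)$. We put $\de_j:=\de$ for $j=p$ and $\de^a:=\de$ for $J_a\ni p$. All other $\de_j$ and $\de^a$ are zero. We define $A_k$, $\Phi$ and $\Phi_p$ by
\[A_k(\de):=\frac{\prod_a[\,|k|_a]_{\de^a}}{\prod_j[k_j]_{\de_j}},\qquad\sum_{k\in\Lambda_p}A_k(\de)Q^k=\Phi+\de\,\Phi_p+O(\de^2).\]
The Batyrev--Borisov mirror map multiplies $Q^k$ by $\prod_p\exp(\Phi_p/\Phi)^{k_p}$.

\begin{thm}\label{thm:toric}
The series $\exp(\Phi_p/\Phi)$ has integer coefficients. This remains true if the sum defining $\Phi_p$ is restricted to $k_p\geq0$.
\end{thm}

Integrality for these mirror maps was conjectured in \cite{GHHPS} for hypersurfaces and in \cite{BS} for complete intersections.

\medskip
\noindent{\bf Remark.} \emph{Our results are algebraic. We do not construct the quantum Kirwan map for general symplectic manifolds, and we do not address the positivity conjectures of \cite{BS}.}
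\medskip

The proof of Theorems \ref{thm:main} and \ref{thm:Fano} starts from a formula of I.~Ciocan-Fontanine and B.~Kim \cite{CK}, which expresses $\tau$ as a count of quasimaps from chains of cylinders. We compute the Euler characteristic of a cotangent line bundle on the corresponding moduli stack by Kawasaki's formula. Semipositivity kills the contribution of every automorphism, except for the simultaneous rotation of all cylinders by one root of unity. What remains is exactly the M\"obius inversion that produces the exponents in (\ref{eq:product}).

The use of Kawasaki's formula to isolate multiple covers is due to A.~Givental and V.~Tonita \cite{GT}. It was applied to Gopakumar--Vafa invariants in \cite{CL}. H.~Jockers and P.~Mayr \cite{JM} proposed, on physical grounds, that $K$-theoretic counts underlie the integral expansions of mirror symmetry. Our proof of Theorem \ref{thm:toric} uses a form of the $q$-Lucas theorem (compare \cite{ABDJ}). Reading off integrality from poles at roots of unity is an idea familiar from \cite{KS}.

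\subsection*{Organization of the article}
Section \ref{sec:back} recalls Kawasaki's formula and introduces the moduli stacks. In Section \ref{subsec:reform} we state a multiple cover formula (Theorem \ref{thm:cover}) and deduce Theorems \ref{thm:main} and \ref{thm:Fano} and Corollary \ref{cor:period} from it. Section \ref{subsec:cover} reduces this formula to two propositions about automorphisms, which are proved in Section \ref{subsec:proofs}. Section \ref{subsec:graph} relates $\tau$ to the moduli stacks. Section \ref{subsec:toric} contains the proof of Theorem \ref{thm:toric} and can be read on its own. The appendix verifies the embedding hypothesis of Kawasaki's formula.

\section{Background and notation}\label{sec:back}

\subsection*{The virtual Kawasaki formula}
Let $\V$ be a Deligne--Mumford stack with a perfect obstruction theory. We write $T^\vir$ for its virtual tangent complex and $\O^\vir$ for its virtual structure sheaf \cite{Le}. The inertia stack of $\V$ parametrizes pairs $(x,g)$ with $g\in\operatorname{Aut}(x)$. We call its connected components \emph{sectors}. On a sector $\SS$ the complex $T^\vir$ splits into a $g$-fixed part $T_\SS$, which is the virtual tangent complex of $\SS$, and a moving part $N_\SS$. For a bundle $V$ on $\SS$ with $g$-eigenbundles $V_\lambda$ we put $\Tr V:=\sum_\lambda\lambda V_\lambda$.

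\begin{thm}[Tonita \cite{To}]\label{thm:Kawasaki}
Assume that $\V$ is a closed substack of a smooth proper Deligne--Mumford stack with the resolution property. Then for every line bundle $\L$ on $\V$ we have
\[\chi(\V,\O^\vir\otimes\L)=\sum_\SS\int_{[\SS]^\vir}\frac{\ch(\Tr\L)\operatorname{td}(T_\SS)}{\ch(\Tr\Lambda_{-1}N_\SS^\vee)}.\]
\end{thm}

We only need two kinds of summands. A sector of negative virtual dimension contributes $0$. Suppose that $\SS$ has virtual dimension zero and that every eigenvalue of $g$ has virtual multiplicity zero in $N_\SS$. Then the constant term of the denominator is $1$. Hence $\SS$ contributes $\deg[\SS]^\vir$ times the eigenvalue of $g$ on $\L$.

\subsection*{Chains}
Let $\MM$ be the stack of prestable curves $\Si$ of genus zero with two markings $z_1,z_2$. It is smooth of dimension $-1$. The \emph{chain} $\Si^\ch$ of $\Si$ is the union of the components $\Si_1,\ldots,\Si_l$ on the path from $z_1$ to $z_2$. The remaining components form \emph{trees}. Let $\CC\subseteq\MM$ be the open substack of curves without trees.

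The contraction $\gamma:\Si\to\Si^\ch$ of the trees exists in families: locally, one adds a section through each $\Si_i$ and stabilizes. It is an isomorphism near the markings and near the nodes of the chain, and it defines a morphism $\MM\to\CC$.

On $\Si_i$ we choose a coordinate $w_i$ that has its zero at the special point of the chain nearer to $z_1$ and its pole at the other one. An automorphism of the chain multiplies $w_i$ by a scalar $\ze_i$. We call the $i$-th node \emph{balanced} iff $\ze_i=\ze_{i+1}$. The versal deformation of the chain is given by $w_{i+1}=t_iw_i$. Hence $\CC$ has \'etale charts
\[[\A^{l-1}/\Gm^l]\cong[\A^1/\Gm]^{l-1}\x B\Gm.\]
The diagonal subgroup $\Gm$ acts on every family of chains. Dividing by its subgroup $\Ga_k$ of order $k$ defines a morphism
\[\phi_k:\CC\to\CC,\qquad\Si\mapsto\Si/\Ga_k.\]
In the charts it raises all $t_i$ and all elements of $\Gm^l$ to the $k$-th power. It is thus locally a product of root stacks and a $\Ga_k$-gerbe. In particular,
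\begin{equation}\label{eq:degree}
\phi_k\text{ is proper and flat of degree }1/k.
\end{equation}

\subsection*{The moduli stacks}
We treat the settings of Theorems \ref{thm:main} and \ref{thm:Fano} together, and call them cases I and II. Let $\be\neq0$.

In case I let $\M_\be$ be the stack of quasimaps $u:\Si\to\X$ of class $\be$, where $\Si$ is a chain and $u$ has positive $\theta$-degree on every component. This is the stack of stable quasimaps of genus zero with two markings. It is Deligne--Mumford and proper over $Y_0$ \cite{CKM,CCK}. By (H), an automorphism of $u$ that acts trivially on $\Si$ is trivial. We put $T:=[\g\to TM\to F]$, in degrees $-1,0,1$. This is the tangent complex of $\X$, regarded as a derived zero locus. We also put $E:=0$.

In case II let $\M_\be:=\overline M_{0,2}(Y,\be)$ and $T:=TY$. For a family of stable maps $u$, the complex $R\gamma_*u^*L_a$ is perfect of rank one, because the trees are contracted to smooth points. Let $L_a^\ch$ be its determinant. This line bundle agrees with $u^*L_a$ away from the images of the trees. Its degree on $\Si_i$ is the degree of $u^*L_a$ on $\gamma^{-1}(\Si_i)$. We define
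\[E_a:=\begin{cases}H^0\big(\Si^\ch,L_a^\ch(-z_1)\big),&\text{if $L_a$ is nef,}\\ H^1\big(\Si^\ch,L_a^\ch(-z_1)\big),&\text{otherwise,}\end{cases}\qquad E:=\bigoplus_aE_a.\]
The other cohomology group vanishes. Hence $E_a$ is a vector bundle of rank $|d_a|$ on $\M_\be$.

In both cases the derived mapping stack provides an obstruction theory for $\M_\be$ over $\MM$, with tangent complex $R\Ga(\Si,u^*T)$. It is perfect, since $u^*T$ is quasi-isomorphic to a vector bundle away from finitely many points. We add $E$ to the obstructions. This multiplies the virtual class by $e(E)$ and the virtual structure sheaf by $\Lambda_{-1}E^\vee$. With this convention,
\begin{equation}\label{eq:Tvir}
T^\vir=T\MM+R\Ga(\Si,u^*T)-E,\qquad\operatorname{rk}T^\vir=\dim Y-1+c(\be).
\end{equation}
The evaluation maps $\ev_1,\ev_2:\M_\be\to Y$ are proper. We denote by $\L$ the cotangent line bundle at $z_1$.

\section{Proof of the main results}\label{sec:proof}

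In Sections \ref{subsec:reform} to \ref{subsec:graph} we assume the hypotheses of Theorem \ref{thm:main} or of Theorem \ref{thm:Fano}.

\subsection{Reformulation as a multiple cover formula}\label{subsec:reform}

\begin{prop}\label{prop:tau}
We have $\tau=\sum_{\be\neq0}Q^\be(\ev_1)_*[\M_\be]^\vir$.
\end{prop}

In case I this is due to \cite{CK}. We give the argument for both cases in Section \ref{subsec:graph}.

Let $B$ be a smooth connected quasi-projective variety with a morphism to $Y\x Y$, such that all the stacks
\[\V_\be:=\M_\be\x_{Y\x Y}B\]
are proper. This holds if $B$ is projective, and also if $B=C\x Y$ with $C$ projective. The stack $\V_\be$ inherits a perfect obstruction theory of virtual dimension
\[e:=\dim B-\dim Y-1+c(\be).\]
We define the integer $\chi_\be(B):=\chi(\V_\be,\O^\vir\otimes\L)$. For $e=0$ we also define the rational number $t_\be(B):=\deg[\V_\be]^\vir$.

\begin{thm}[Multiple cover formula]\label{thm:cover}
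The following statements hold.
\begin{enumerate}[(i)]
\item If $e<0$ then $\chi_\be(B)=0$.
\item If $e=0$ and $c(\be)>0$ then $\chi_\be(B)=t_\be(B)$.
\item If $e=0$ and $c(\be)=0$ then
\[\chi_\be(B)=\sum_{k\mid\be}\frac{\mu(k)}k\,t_{\be/k}(B).\]
\end{enumerate}
\end{thm}

This theorem is proved in Section \ref{subsec:cover}.

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:Fano}]
By Proposition \ref{prop:tau}, the coefficient of $Q^\be$ in $\tau^0$ vanishes unless $c(\be)=1$. In that case it equals $t_\be(\{y\}\x Y)$, for any $y\in Y$. This is an integer by Theorem \ref{thm:cover}(ii).

Assume now that $c(\be)=0$. We define
\[\K_\be:=(\ev_1)_*(\O^\vir\otimes\L)\in K(Y),\qquad N_\be:=\det\K_\be.\]
Let $\iota:C\to Y$ be a morphism from a smooth connected projective variety. Base change gives $\chi_\be(C\x Y)=\chi(C,\iota^*\K_\be)$. Taking for $C$ a point, Theorem \ref{thm:cover}(i) shows that $\K_\be$ has rank zero.

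Next let $C$ be the normalization of a complete curve in $Y$. By Riemann--Roch and Theorem \ref{thm:cover}(iii),
\[\deg\iota^*N_\be=\sum_{k\mid\be}\frac{\mu(k)}k\,t_{\be/k}(C\x Y).\]
By M\"obius inversion, $t_\be(C\x Y)=\sum_{k\mid\be}\frac1k\deg\iota^*N_{\be/k}$. Proposition \ref{prop:tau} identifies the left hand side with the coefficient of $Q^\be$ in $\lan\tau^2,[C]\ran$. Hence
\[\lan\tau^2,[C]\ran=-\sum_{\be\neq0,\ c(\be)=0}\deg(\iota^*N_\be)\,\log(1-Q^\be),\]
which is (\ref{eq:product}).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:period}]
We apply Theorem \ref{thm:Fano} to $Y\x\P^1$ and the single line bundle $L:=K_Y\boxtimes\O(-1)$. Here $c$ is the degree over $\P^1$. The classes with $c=0$ are therefore the classes $\be$ of $Y$. For such a class, with $d:=c_1(Y)\cdot\be$, formula (\ref{eq:I Fano}) gives
\[I_\be=(-1)^{d-1}(d-1)!\,\lan\psi^{d-2}\,\mathrm{pt}\ran_{0,1,\be}\;L\,z^{-1}+O(z^{-2}),\]
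where the first term is absent for $d=1$. In particular $I_0=1$.

We take $C:=\{y\}\x\P^1$, on which $L$ has degree $-1$, and substitute $Q^\be\mapsto(-t)^d$. It follows that $\exp\sum_dp_dt^d/d\in\Z[[t]]$. This series therefore equals $\prod_d(1-t^d)^{-m_d}$ with integers $m_d$. Taking logarithms gives $p_d=\sum_{k\mid d}km_k$, and hence $\sum_{k\mid d}\mu(k)p_{d/k}=dm_d$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:cover}}\label{subsec:cover}

Let $\ze$ be a primitive $k$-th root of unity. An automorphism $g$ of a point of $\M_\be$ is called a \emph{rotation by $\ze$} iff $g^k=1$ and $g$ acts on the chain as the element $\ze$ of the diagonal $\Gm$. The identity is the rotation by $1$.

\begin{prop}[Dimension of the sectors]\label{prop:dim}
Let $g$ be an automorphism of a point of $\M_\be$. Then
\[\dim(T^\vir)^g\leq\dim Y-1+c(\be).\]
Equality holds if and only if $g=1$, or $c(\be)=0$ and $g$ is a rotation. In these cases every eigenvalue of $g$ other than $1$ has virtual multiplicity zero in $T^\vir$.
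\end{prop}

\begin{prop}[Degree of the sectors]\label{prop:sector}
The rotations by $\ze$ form an open and closed substack $\V_\be^\ze$ of the inertia stack of $\V_\be$. It is empty unless $k$ divides $\be$. If $k$ divides $\be$ and $e=c(\be)=0$, then
\[\deg[\V_\be^\ze]^\vir=\frac1k\,t_{\be/k}(B).\]
\end{prop}

These two propositions are proved in Section \ref{subsec:proofs}.

\begin{proof}[Proof of Theorem \ref{thm:cover}]
By Lemma \ref{le:embed} in the appendix, Theorem \ref{thm:Kawasaki} applies to $\V_\be$. The virtual tangent complex of $\V_\be$ differs from (\ref{eq:Tvir}) by $TB-T(Y\x Y)$, on which automorphisms act trivially. By Proposition \ref{prop:dim}, every sector thus has virtual dimension at most $e$. This implies (i).

Assume that $e=0$. If $c(\be)>0$ then only the identity contributes, and (ii) follows. If $c(\be)=0$ then only the rotations contribute. By Propositions \ref{prop:dim} and \ref{prop:sector}, the rotations by a primitive $k$-th root of unity $\ze$ contribute $\ze^{-1}t_{\be/k}(B)/k$. The sum of the primitive $k$-th roots of unity is $\mu(k)$. This proves (iii).
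\end{proof}

\subsection{Proofs of the results of Section \ref{subsec:cover}}\label{subsec:proofs}

\begin{proof}[Proof of Proposition \ref{prop:dim}]\setcounter{claim}{0}
Let $\Ga$ be the finite cyclic group generated by $g$. It acts on $\Si^\ch$ and preserves each $\Si_i$. We denote by $k_i$ the order of the scalar $\ze_i$, by $\nu$ the number of unbalanced nodes of the chain, and by $\be_i$ the class of $u$ on $\gamma^{-1}(\Si_i)$.

For a component $D$ of $\Si$, let $m_D$ be the cardinality of the $\Ga$-orbit of a general point of $D$. Let $i(D)$ be the index with $\gamma(D)\subseteq\Si_{i(D)}$. Then $m_D\geq k_{i(D)}$, with equality if $D$ belongs to the chain.

\begin{claim}\label{claim:curve}
We have $\dim(T\MM)^\Ga\leq-1-\nu$. If $g$ is a rotation, then $T\MM=-1$ as a virtual representation of $\Ga$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:curve}]
The virtual representation $T\MM$ consists of the smoothings of the nodes and the deformations of the pointed components, minus their infinitesimal automorphisms. Each $\Si_i$, with its two special points on the chain, contributes the trivial representation with sign $-1$. Each node of the chain contributes a line, which is invariant if and only if the node is balanced. The invariant part of these terms has dimension $-l+(l-1-\nu)=-1-\nu$.

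Let $D$ be a component of a tree. Consider the node of $D$ that leads towards the chain. Let $\ell'$ be the tangent line of $D$ at this node, and $\ell$ the tangent line of the other branch. Then $D$ contributes the following virtual representation of its stabilizer:
\[\ell\otimes\ell'+\ell-1-(\ell')^{-1}.\]
Its terms account for the smoothing of the node, the position of the node, and the vector fields on $D$ that vanish there. If $\ell$ is trivial, the invariant part has dimension $0$. If $\ell$ is not trivial, it has dimension at most $0$. The orbit of $D$ contributes the induced representation, so the inequality follows.

If $g$ is a rotation, then $\nu=0$ and $\Ga$ permutes the trees freely. The stabilizers are trivial, so the trees contribute zero. This proves Claim \ref{claim:curve}.
\end{proof}

Let $f:\Si\to\bar\Si:=\Si/\Ga$ be the quotient map. The curve $\bar\Si$ is nodal of genus zero.

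\begin{claim}\label{claim:descend}
The map $u$ descends to a map $\bar u$ on $\bar\Si$. In case II the line bundles $L_a^\ch$ descend to $\Si^\ch/\Ga$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:descend}]
Where $u$ takes values in $Y$, it is an invariant morphism to a scheme, and hence descends. This settles the first statement in case II. In case I every base point lies in the open orbit $\C^*$ of some $\Si_i$. The subgroup of $\Ga$ that acts trivially on $\Si_i$ acts trivially on $u|_{\Si_i}$, since this holds generically. The quotient group acts freely on the open orbit. So $u$ descends there, too.

At the nodes and markings of the chain, the fibre of $L_a^\ch$ is a fibre of $L_a$, on which $\Ga$ acts trivially. The stabilizer of any other point of $\Si_i$ fixes $\Si_i$ pointwise. It acts on $L_a^\ch|_{\Si_i}$ by a constant character, which is therefore trivial. This proves Claim \ref{claim:descend}.
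\end{proof}

By Claim \ref{claim:descend} and Riemann--Roch on the quotient curves, we have
\[\dim R\Ga(\Si,u^*T)^\Ga=\dim Y+\sum_D\frac{\deg u^*T|_D}{m_D},\qquad\dim E^\Ga=\sum_i\sum_a\frac{|L_a\cdot\be_i|}{k_i}.\]
In the second formula we used that all $L_a\cdot\be_i$ have the same sign for fixed $a$. Combining this with (\ref{eq:Tvir}) and Claim \ref{claim:curve}, we obtain
\begin{equation}\label{eq:bound}
\dim(T^\vir)^\Ga\leq\dim Y-1-\nu+\sum_i\frac{c(\be_i)}{k_i}-\sum_D\Big(\frac1{k_{i(D)}}-\frac1{m_D}\Big)\deg u^*T|_D.
\end{equation}
Only components of trees contribute to the last sum. They occur only in case II, where $\deg u^*T|_D>0$ for every non-constant component, because $Y$ is Fano. Furthermore, $c(\be_i)\geq0$ by semipositivity. The asserted inequality follows.

Assume that equality holds. Then $\nu=0$, so all $\ze_i$ are equal to one root of unity $\ze$, say of order $k$. Moreover, $k=1$ or $c(\be)=0$. Finally, $m_D=k$ for every non-constant component $D$ of a tree. Hence $g^k$ fixes the chain and all non-constant components pointwise. By stability, the leaves of the trees are non-constant, so $g^k$ preserves every component and every node. A constant component has at least three special points, so it is fixed pointwise as well. Thus $g^k=1$, and $g$ is a rotation.

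Conversely, let $g$ be a rotation of order $k$, and let $\lambda\neq1$ be a $k$-th root of unity. The group $\Ga$ acts freely away from the nodes and markings of the chain. Hence the $\lambda$-eigensheaf of $f_*\O_\Si$ has rank one on every component. Its Euler characteristic is zero, since $R\Ga(\Si,\O_\Si)$ is the trivial representation $\C$. By the projection formula, $\lambda$ has multiplicity
\[\deg\bar u^*T=\tfrac1k\deg u^*T\]
in $R\Ga(\Si,u^*T)$. The same argument on $\Si^\ch$ shows that it has multiplicity $|d_a|/k$ in $E_a$. (The fibre of $L_a^\ch$ at $z_1$ is a trivial representation.) By Claim \ref{claim:curve}, the multiplicity of $\lambda$ in $T^\vir$ is therefore $c(\be)/k$. For $c(\be)=0$ this vanishes, which gives the remaining assertions.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sector}]
In a family of pairs $(u,g)$ the order of $g$ is locally constant. So is the element $(\ze_1,\ldots,\ze_l)\in\Gm^l$ by which $g$ acts in a chart of $\CC$. An unbalanced node cannot be smoothed $g$-equivariantly. It follows that $\V_\be^\ze$ is open and closed.

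Consider a family of maps with a rotation $g$ by $\ze$, and let $\bar\Si$ be the quotient family. The action is free away from the nodes and markings of the chain. Near these points $u$ takes values in $Y$, and $\gamma$ is an isomorphism. This has two consequences. First, $u$ descends to a family $\bar u$, which is stable and has class $\be/k$. Second,
\[\bar\Si^\ch=\Si^\ch/\Ga_k,\qquad\Si=\bar\Si\x_{\bar\Si^\ch}\Si^\ch.\]
Conversely, given $\bar u$ and a chain $\Si^\ch$ with an identification $\Si^\ch/\Ga_k\cong\bar\Si^\ch$, the last formula defines a stable object of class $\be$ with a rotation by $\ze$. The evaluation maps of $u$ and $\bar u$ agree. Hence
\[\V_\be^\ze\cong\V_{\be/k}\x_{\CC,\phi_k}\CC.\]
In the same way, the stack of curves with a rotation by $\ze$ is $\MM\x_{\CC,\phi_k}\CC$.

The obstruction theory of $\V_\be^\ze$ relative to the latter stack is the invariant part of the relative obstruction theory of $\V_\be$. The invariant part of $R\Ga(\Si,u^*T)$ is $R\Ga(\bar\Si,\bar u^*T)$. The line bundle $L_a^\ch$ is the pullback of the corresponding bundle for $\bar u$, and the invariant part of the direct image of $\O(-z_1)$ is $\O(-\bar z_1)$. So the invariant part of $E$ is the bundle $E$ of $\bar u$.

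Thus the relative obstruction theory of $\V_\be^\ze$ is pulled back from $\V_{\be/k}$. It follows that $[\V_\be^\ze]^\vir$ is the flat pullback of $[\V_{\be/k}]^\vir$. The formula for its degree now follows from (\ref{eq:degree}).
\end{proof}

\subsection{Proof of Proposition \ref{prop:tau}}\label{subsec:graph}

\begin{proof}[Proof of Proposition \ref{prop:tau}]
We define a graph space $\G_\be$ as follows. In case I it parametrizes quasimaps of class $\be$ whose domain is either $\P^1$, marked at $z_1=\infty$, or $\P^1$ together with a chain whose point $z_2$ is attached at $\infty$. Every component of the attached chain has positive $\theta$-degree, and $0$ is allowed to be a base point. This is the locus in the one-pointed graph space of \cite{CK} on which the marking lies over $\infty$.

In case II it parametrizes stable maps to $Y\x\P^1$ of class $(\be,1)$ with one marking $z_1$, which lies over $\infty$. Here $\Si^\ch$ denotes the path from $z_1$ to the component that maps isomorphically to $\P^1$, and $E$ is defined as before.

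In both cases we equip $\G_\be$ with the obstruction theory $R\Ga(\Si,u^*T)-E$, relative to the smooth stack of domains. The group $\Gm$ acts on $\G_\be$, and $\ev_1:\G_\be\to Y$ is proper and invariant. Hence
\begin{equation}\label{eq:poly}
(\ev_1)_*[\G_\be]^\vir\in H^*(Y;\Q)[z].
\end{equation}

We put $\F_0:=Y$, and in case II we put $\F_\be:=\overline M_{0,1}(Y,\be)$ for $\be\neq0$. The fixed loci in $\G_\be$ are $\F_\be$ and the stacks $\F_{\be'}\x_Y\M_{\be''}$ with $\be'+\be''=\be$ and $\be''\neq0$. Here $\be'$ is the class concentrated over $0$, and $\be''$ is the class over $\infty$. The second factor of the fibre product is taken along $\ev_2$.

In case I the factor $\F_{\be'}$ contributes $I_{\be'}$ to the localization formula, by definition. In case II the smoothing and the position of the node at $0$ give the denominator $z(z-\psi)$. Furthermore, the restriction of $L_a^\ch$ to $\P^1$ is $L_a\otimes\O(d\cdot0)$ with $d:=L_a\cdot\be'$. For $d\geq0$ the weights of $H^0(\O(d\cdot0-\infty))$ are $jz$ with $1\leq j\leq d$. For $d<0$ the weights of $H^1(\O(d\cdot0-\infty))$ are $-jz$ with $0\leq j<-d$. So the contribution is again $I_{\be'}$, as defined in (\ref{eq:I Fano}).

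If $\be''\neq0$, the exact sequence
\[0\to L_a^\ch|_{\P^1}(-\infty)\to L_a^\ch(-z_1)\to L_a^\ch(-z_1)|_{\text{attached chain}}\to0\]
shows that the remaining part of $E$ is the bundle $E$ of $\M_{\be''}$. The smoothing of the node at $\infty$ has weight $-z-\psi_2$. The position of this node is fixed. Virtual localization \cite{GP} therefore gives
\[\sum_\be Q^\be(\ev_1)_*[\G_\be]^\vir=I+\sum_{\be\neq0}Q^\be(\ev_1)_*\Big(\frac{\ev_2^*I}{-z-\psi_2}\cap[\M_\be]^\vir\Big).\]
By (\ref{eq:poly}) the coefficient of $z^{-1}$ on the left vanishes. On the right it is
\[I_1-I_0\sum_{\be\neq0}Q^\be(\ev_1)_*[\M_\be]^\vir.\]
This proves Proposition \ref{prop:tau}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:toric} (Batyrev--Borisov mirror maps)}\label{subsec:toric}

\begin{proof}[Proof of Theorem \ref{thm:toric}]\setcounter{claim}{0}
For $n\in\Z$ we define $(n)_X\in\Q(q,X)$ by $(0)_X:=1$ and $(n)_X=(1-Xq^n)\,(n-1)_X$. We put $X_j:=X$ for $j=p$ and $X^a:=X$ for $J_a\ni p$. All other $X_j$ and $X^a$ equal $1$. For $k\in\Lambda_p$ let
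\[\widetilde A_k:=\frac{\prod_a(|k|_a)_{X^a}}{\prod_j(k_j)_{X_j}}.\]
This function is regular at $X=1$. Its Taylor coefficients in $X-1$ lie in the ring
\[R:=\Z\big[q^{\pm1},\,(1-q^i)^{-1}:i\geq1\big].\]
Since $\widetilde A_0=1$, the same is true of the coefficients $c_k$ defined by
\[\sum_kc_k(q)Q^k:=\partial_X\log\sum_{k\in\Lambda_p}\widetilde A_kQ^k\ \Big|_{X=1}.\]
We write $\Phi_p/\Phi=\sum_{k\neq0}t_kQ^k$, and we set $t_{k/m}:=0$ if $m$ does not divide $k$.

\begin{claim}\label{claim:pole}
Let $\ze$ be a primitive $m$-th root of unity and $k\neq0$. Then $h\,c_k(\ze e^h)$ is holomorphic at $h=0$, with value $t_{k/m}/m$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:pole}]
We substitute $q=\ze e^h$ and $X=e^{\de h}$. Let $n=mn'+\rho$ with $0\leq\rho<m$. Then
\begin{equation}\label{eq:Lucas}
(n)_X=(-m^2h)^{n'}\,[n']_{\de/m}\,U_n(h,\de),\qquad U_n(0,\de)=\prod_{i=1}^\rho(1-\ze^i),
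\end{equation}
where $U_n$ is holomorphic and invertible near $(0,0)$. This follows from the recursion for $(n)_X$, applied upwards and downwards from $n=0$. One uses that $\prod_{i=1}^{m-1}(1-\ze^i)=m$, and that $1-Xq^{mi}$ equals $-mh(i+\de/m)$ times a unit with value $1$ at $h=0$.

Now write $k=mk'+\rho$ with $0\leq\rho_j<m$ for all $j$. By (\ref{eq:Lucas}), the function $\widetilde A_k$ is holomorphic in $(h,\de)$ and divisible by $h$ to the power $\sum_a\lfloor|\rho|_a/m\rfloor$. So it vanishes at $h=0$, unless $|\rho|_a<m$ for all $a$. In the latter case the lattice point
\[-\sum_jk_j'v_j=\sum_j\frac{\rho_j}m\,v_j\]
lies in $\frac{m-1}m\Delta$, and hence in the interior of $\Delta$. It is therefore zero. Thus $k'$ and $\rho$ both lie in $\Lambda_p$. By (\ref{eq:Lucas}) we then have $\widetilde A_k|_{h=0}=w_\rho A_{k'}(\de/m)$, with a constant $w_\rho$ that depends only on $\rho$ and $\ze$, and $w_0=1$.

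Conversely, $mk'+\rho\in\Lambda_p$ for all such $k'$ and $\rho$. It follows that
\[\sum_k\widetilde A_kQ^k\,\Big|_{h=0}=\Big(\sum_\rho w_\rho Q^\rho\Big)\sum_{k'\in\Lambda_p}A_{k'}(\de/m)\,Q^{mk'}.\]
We take the logarithmic derivative with respect to $\de$ at $\de=0$. Since $\partial_\de=h\,\partial_X$ there, Claim \ref{claim:pole} follows.
\end{proof}

We define rational numbers $n_k$ by $t_k=\sum_{l\mid k}n_{k/l}/l$, and consider the rational function
\[c_k(q)-\sum_{l\mid k}\frac{n_{k/l}}{q^l-1}.\]
At $q=\ze e^h$, the sum has polar part
\[\frac1h\sum_{m\mid l\mid k}\frac{n_{k/l}}l=\frac{t_{k/m}}{mh}.\]
By Claim \ref{claim:pole} the function therefore has no poles at roots of unity. Hence it is a Laurent polynomial in $q$.

It follows that for every sufficiently large prime $N$, the coefficient of $q^N$ in the expansion of $c_k$ at $q=0$ is $-n_k$. Since $R\subseteq\Z((q))$, we conclude that $n_k\in\Z$. Thus
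\[\exp(\Phi_p/\Phi)=\prod_{k\neq0}(1-Q^k)^{-n_k}\]
has integer coefficients.

Finally, $k_p\geq0$ if and only if $k_p'\geq0$. Hence the same proof works with $\Lambda_p$ replaced by its submonoid $\{k_p\geq0\}$. This does not change $\Phi$, because $A_k(0)=0$ for $k_p<0$. This proves Theorem \ref{thm:toric}.
\end{proof}

\appendix
\section{An embedding of the moduli stacks}

The following lemma was used in the proof of Theorem \ref{thm:cover}.

\begin{lemma}\label{le:embed}
The stack $\V_\be$ is a closed substack of a smooth proper Deligne--Mumford stack with the resolution property.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{le:embed}]\setcounter{claim}{0}
We choose a locally closed embedding $B\subseteq\P^b$. For all $N$ and $d$ the stack
\[\mathcal Z:=\overline M_{0,2}(\P^N,d)\x\P^b\]
is smooth and proper. It is a quotient stack with projective coarse moduli space, and hence has the resolution property \cite{FP,Kr}. In case II a projective embedding of $Y$ embeds $\V_\be$ in such a stack $\mathcal Z$. The image is closed, since $\V_\be$ is proper.

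Consider case I. We choose a line bundle $\Theta$ on $\X$, associated with a power of $\theta$, and sections $f_0,\ldots,f_n$ of $\Theta$ with the following properties: their common zero locus is $\X\setminus Y$, and they embed $Y$ in $\P^n\x Y_0$.

For a family in $\M_\be$, the bundle $u^*\Theta$ has positive degree on every component. Let $d$ be its total degree. Rigidified line bundles on families of genus zero curves are determined by their multidegrees. Hence the action of $\Gm$ on the chain lifts uniquely to $u^*\Theta$, if we require it to be trivial at $z_1$. Up to a common sign, the weights on the space of sections are $0,\ldots,d$. We decompose $u^*f_i=\sum_{j=0}^df_{ij}$ accordingly.

At each node and each marking some $u^*f_i$ is non-zero, and hence so is some $f_{ij}$. A weight vector that is non-zero at such a point has no zeros on the adjacent open orbits. So the $f_{ij}$ have no common zero. They define a stable map of degree $d$ to $\P^N$, where $N+1=(n+1)(d+1)$. We thus obtain a proper morphism $\nu:\V_\be\to\mathcal Z$. It is representable, since automorphisms of quasimaps act faithfully on the curve.

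Let $U$ be a faithful representation of $G$. We denote by $u^*U$ the associated vector bundle on $\Si$.

\begin{claim}\label{claim:ample}
The line bundle $\det R\Ga(\Si,u^*U)^{-1}$ is ample on every geometric fibre of $\nu$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:ample}]
A point of $\mathcal Z$ determines $\Si$ and the sections $u^*f_i=\sum_jf_{ij}$, up to a common isomorphism. It also determines the point of $B$, and hence the image of $u$ in $Y_0$. So it determines the base points of $u$ and the restriction of $u$ to their complement.

A point of the fibre is therefore determined by an extension of a fixed $G$-bundle across the base points. This gives an injective morphism from the reduced fibre to a product of affine Grassmannians of $G$. These are closed in the affine Grassmannians of $GL(U)$. The morphism is finite, since the fibre is proper. Up to a constant line, our bundle is the pullback of the product of the Pl\"ucker line bundles. This proves Claim \ref{claim:ample}.
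\end{proof}

By Claim \ref{claim:ample} this line bundle is ample relative to $\nu$. The direct image of a high power of it is a quotient of a vector bundle on $\mathcal Z$. Hence $\V_\be$ embeds in a projective bundle over $\mathcal Z$. This bundle is smooth and proper and has the resolution property.
\end{proof}

\end{document}
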